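\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\SS{\mathbb S}
\def\p{\partial}
\def\bar{\overline}
\def\tilde{\widetilde}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}

\title[Inverse problem for anisotropic elastic waves]{Inverse problem for anisotropic elastic waves in a medium perturbed by white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The density-normalized stiffness tensor of a three-dimensional elastic body has 21 independent components. We ask if they are determined by the scattering relation of the fastest wave, that is, by its travel times and tangential slownesses at the surface. We add to an arbitrary smooth tensor field one realization of a smoothed white noise, of arbitrarily small amplitude, and prove that the answer is positive with probability one. The realization is unknown, and uniqueness holds among all fields of a fixed finite smoothness whose fastest wave is separated from the other two. No material symmetry, analyticity or convexity is assumed, and caustics and trapped rays are allowed. Moreover, the data on any open set of rays determine the whole tensor along those rays. The same conclusions hold for a residual set of $C^k$ fields.
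\end{abstract}

\maketitle

\section{Introduction}

The displacement $\mathbf u$ of an elastic body $\Omega\subset\R^3$ satisfies
\begin{equation}\label{elastic}
\rho\,\p_t^2\mathbf u_i-\sum_{j,l,m=1}^3\p_j\big(c_{ijlm}\,\p_m\mathbf u_l\big)=0,\qquad i=1,2,3,
\end{equation}
where $\rho(x)$ is the density and $c(x)$ is the stiffness tensor. The rays of this equation depend only on $a=c/\rho$. The fastest waves are called quasi-pressure waves, or qP waves. The problem of anisotropic travel time tomography is to recover the 21 components of $a$ from the times, points and slownesses with which the qP rays enter and leave $\Omega$.

This is not possible for every $a$: in an isotropic medium the qP rays carry no information on the shear speed. We show that it is possible for almost every $a$, see Theorem \ref{main}. The theorem is local in the set of rays, and it has the following consequences:
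\begin{itemize}
\item[(i)] the full qP scattering relation almost surely determines $a$ in $\Omega$, with no gauge freedom,
\item[(ii)] the same is true for a residual set of $C^k$ fields, and
\item[(iii)] waves sent and recorded outside $\Omega$ almost surely determine $c/\rho$.
\end{itemize}
The fields covered have finite, arbitrarily high, smoothness. We do not treat $C^\infty$-generic fields, stability, or the separation of $\rho$ from $c$.

For isotropic media the two wave speeds are determined by boundary measurements under a simplicity assumption \cite{Rachele} or a convex foliation assumption \cite{SUV1}. See also the recent rigidity result \cite{ISY} for homogeneous Lam\'e systems. For transversely isotropic media, some of the parameters are recovered under further hypotheses in \cite{MR,dHUV}. Other uniqueness results require the coefficients to be piecewise analytic \cite{dHNZ} or piecewise constant \cite{CNO}. We know of no earlier interior uniqueness result from boundary data in which all 21 components vary freely in a non-analytic class.

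The qP rays are the geodesics of a Finsler metric. For Riemannian metrics, lens rigidity holds under a convex foliation assumption \cite{SUV2}, and in a neighborhood of a generic metric from suitable classes \cite{SU1,SU2}. Finsler metrics in general are not determined by such data \cite{Ivanov}, so the special structure of elasticity has to be used. The results \cite{dHILS1,dHILS2} recover Finsler geometry from richer data, namely from interior sources or from the broken scattering relation, which tells which rays meet. The use of the latter goes back to \cite{KLU}. The pointwise problem of recovering a generic tensor from a piece of its slowness surface was treated by algebraic geometry in \cite{dHILV}. Theorem \ref{algebra} below is a version of that result in which the surface is known only up to an affine map.

The main idea is taken from Helin, Lassas and Oksanen \cite{HLO}. They showed that one realization of white noise marks all rays at once, and that the marks can be read by pairing with localized oscillating test functions. In their work the noise is the source, and the pairings match the two ends of a geodesic. Here the noise is in the medium. It marks the interior points, and the pairings reveal which rays pass through a common point. Independence of different frequencies takes over the role of independence of different times. Single realizations of a random coefficient were used earlier in \cite{LPS,CHL} to recover its statistical parameters, whereas we recover the realization itself.

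\section{Statement of the results}

Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary. We choose the unit of length so that $\bar\Omega\subset(-1,1)^3$, and regard $\Omega$ as a subset of $\T=(\R/2\pi\mathbb Z)^3$. Let $E$ be the 21-dimensional Euclidean space of real tensors with $a_{ijlm}=a_{jilm}=a_{lmij}$. The Christoffel matrix of $a\in E$ and the associated biquadratic form are
\[
\Gamma_a(p)_{il}=\sum_{j,m}a_{ijlm}p_jp_m,\qquad q_a(u,p)=u\cdot\Gamma_a(p)u .
\]
A field $a\in C^k(\bar\Omega;E)$ is \emph{admissible} if for all $x\in\bar\Omega$ and $p\in\R^3\setminus0$
\begin{itemize}
\item[(A1)] $\Gamma_{a(x)}(p)$ is positive definite, and
\item[(A2)] its largest eigenvalue is simple.
\end{itemize}
These are open conditions, and they hold for isotropic solids. We extend fields to $C^k$ fields on $\T$, and then (A1) and (A2) hold near $\bar\Omega$.

Let $h(x,p)$ be the square root of the largest eigenvalue. A \emph{ray} is a solution of
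\[
\dot x=\p_ph,\qquad \dot p=-\p_xh,\qquad h(x,p)=1 .
\]
The function $h^2=\max_{|u|=1}q_{a(x)}(u,\cdot)$ is touched from below, at each $p\neq0$, by a positive definite quadratic form. Hence $\p_p^2(h^2)>0$, and the slowness surface $\{p;\ h(x,p)=1\}$ is strictly convex.

Let $B_a$ be the set of $y=(x,\eta)\in T^*\p\Omega$ such that $\eta$ is the tangential part of some $p$ with $h(x,p)<1$. For $y\in B_a$ there is exactly one ray $(x(y,t),p(y,t))$ that starts from $x$, points into $\Omega$, and has the tangential slowness $\eta$. Let $\ell(y)\in(0,\infty]$ be its first return time to $\p\Omega$. Let $D_a$ be the open set of those $y$ for which the ray returns, and does so transversally. The \emph{scattering relation} is
\[
\Sigma_a(y)=(\ell(y),z(y),\zeta(y)),\qquad y\in D_a,
\]
where $z(y)$ is the point of return and $\zeta(y)\in T^*_{z(y)}\p\Omega$ is the tangential slowness there. Away from caustics, $-\eta$ and $\zeta$ are the derivatives of the travel time with respect to the two end points. In particular, the boundary values of $a$ are not part of the data.

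Let $W$ be $E$-valued Gaussian white noise on $\T$. Its coefficients in the real orthonormal Fourier basis are independent standard Gaussians. Fix $a_0\in C^\infty(\T;E)$, a number $\delta>0$, an integer $k\ge14$ and a number $s$ with
\begin{equation}\label{ks}
k+3<s<2k-10,
\end{equation}
and set
\begin{equation}\label{random}
a=a_0+\delta(1-\Delta)^{-s/2}W .
\end{equation}
Almost surely $a\in H^\sigma(\T)$ for all $\sigma<s-3/2$, whence $a\in C^k$. If $a_0$ is admissible, the probability that $a$ is admissible tends to one as $\delta\to0$.

\begin{theorem}\label{main}
With probability one, the field \eqref{random} has the following property whenever it is admissible. Let $\tilde a\in C^k(\bar\Omega;E)$ be any admissible field, and let $U\subset D_a\cap D_{\tilde a}$ be any open set on which $\Sigma_a=\Sigma_{\tilde a}$. Then
\[
\tilde a(x(y,t))=a(x(y,t)),\qquad y\in U,\quad 0\le t\le\ell(y).
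\]
If $U$ is dense in $D_a$, then $\tilde a=a$ in $\bar\Omega$.
\end{theorem}

The exceptional null set does not depend on $\tilde a$ or $U$. Thus $\tilde a$ may depend on the realization, and it need not be close to $a$.

\begin{corollary}\label{baire}
Let $k\ge16$. The fields having the property in Theorem \ref{main} form a residual subset of the admissible fields in $C^k(\bar\Omega;E)$.
\end{corollary}

For the next statement, a \emph{medium} is a pair $(c,\rho)$ of class $C^k$ on $\R^3$, constant outside a compact set, such that $\rho>0$, $c$ is positive definite on symmetric matrices, and $c/\rho$ is admissible on $\bar\Omega$.

\begin{corollary}\label{waves}
Let $(c,\rho)$ and $(\tilde c,\tilde\rho)$ be media that coincide outside $\Omega$, and let $c/\rho$ have the property in Theorem \ref{main}. Suppose that for all initial data in $C_0^\infty(\R^3\setminus\bar\Omega)$ the two solutions of \eqref{elastic} coincide on $(0,\infty)\times(\R^3\setminus\bar\Omega)$. Then $\tilde c/\tilde\rho=c/\rho$.
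\end{corollary}

By gluing solutions along $\p\Omega$, the hypothesis on the solutions holds if the two media have the same Dirichlet-to-Neumann map on $(0,\infty)\times\p\Omega$.

\subsection{Outline of the proof}
The space of rays has dimension four. The rays through a given point form a surface in it. The conormal planes of these surfaces at a ray $y$ sweep out a cone $\mathcal C_a(y)$ of dimension three.

In Section \ref{sec:direct} we linearize the data around the low frequency part of the field. In Section \ref{sec:pairing} we pair the linearization with a test function that oscillates in a direction $\mu$. For any field the pairing is negligible if $\mu$ is outside the cone of that field. For the random field it is almost surely not negligible for a dense set of $\mu$ in the cone. Equality of the data therefore gives
\[
\mathcal C_a(y)\subset\mathcal C_{\tilde a}(y).
\]

In Section \ref{sec:recovery} we deduce that, locally, rays which meet for $a$ also meet for $\tilde a$, and that the slowness surfaces at the two meeting points are affinely equivalent. By the algebraic result of Section \ref{sec:algebra}, the map between the meeting points is then conformal. Equality of the travel times and Liouville's theorem show that it is the identity.

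\section{The direct problem}\label{sec:direct}

In this section $a$ and $\tilde a$ are arbitrary admissible $C^k$ fields. A tilde marks the objects that belong to $\tilde a$.

\subsection{Rays and their variations}
Let $\alpha=\eta\cdot dx$ be the canonical one-form on $T^*\p\Omega$. As $h$ is homogeneous of degree one, its flow preserves $p\cdot dx$, and $p\cdot\dot x=1$ on rays. Hence $(y,t)\mapsto(x,p)$ is a local $C^{k-1}$ diffeomorphism into $\{h=1\}$, and
\begin{equation}\label{contact}
p\cdot dx=\alpha+dt .
\end{equation}
In particular, $(y,t)\mapsto x(y,t)$ is a submersion. For $y\in D_a$ define the planes
\begin{align*}
\Lambda(y,t)&=\{Y\in T_yD_a;\ \p_yx(y,t)Y\in\R\,\dot x(y,t)\},\\
L(y,t)&=\{\mu\in T_y^*D_a;\ (\mu,0)=\xi\cdot dx(y,t)\text{ for some }\xi\in\R^3\},
\end{align*}
where $dx$ is the differential with respect to $(y,t)$. The second plane is the annihilator of the first. We set
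\[
\mathcal C_a(y)=\bigcup_{0\le t\le\ell(y)}L(y,t).
\]

\begin{lemma}\label{rays}
Let $y\in D_a$, and let all times belong to $[0,\ell(y)]$.
\begin{itemize}
\item[(a)] $\Lambda(y,t)$ is Lagrangian for $d\alpha$. Thus $L(y,t)=d\alpha(\Lambda(y,t),\cdot)$.
\item[(b)] The curve $t\mapsto\Lambda(y,t)$ in the Grassmannian is an immersion. A fixed Lagrangian plane meets $\Lambda(y,t)$ nontrivially for only finitely many $t$.
\item[(c)] If $x(y,t_1)=x(y,t_2)$ and $p(y,t_1)=\pm p(y,t_2)$, then $t_1=t_2$. The curve $x(y,\cdot)$ has finitely many self-intersections.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(x_Y(t),p_Y(t))$ be the derivative of $(x,p)$ at $(y,t)$ in the direction $(Y,-\alpha(Y))$. It solves the linearized Hamilton equations. By \eqref{contact},
\[
p\cdot x_Y=0,\qquad d\alpha(Y,Y')=p_Y\cdot x_{Y'}-p_{Y'}\cdot x_Y .
\]
So $Y\in\Lambda(y,t)$ if and only if $x_Y(t)=0$, and (a) follows.

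Let $0\ne Y\in\Lambda(y,t_0)$. At $t_0$ the vector $p_Y$ is nonzero and tangent to the slowness surface, and $\dot x_Y=\p_p^2h\,p_Y$. Thus $b=p_Y\cdot\dot x_Y>0$ at $t_0$. If $Y'\in\Lambda(y,t)$ and $(Y',t)\to(Y,t_0)$, then
\[
d\alpha(Y,Y')=p_Y(t_0)\cdot x_{Y'}(t_0)=(t_0-t)(b+o(1)).
\]
This shows that the velocity of the curve is nonzero. It also shows that $Y$ and $Y'$ cannot lie in a common Lagrangian plane when $t\ne t_0$ and $(Y',t)$ is close to $(Y,t_0)$. Now (b) follows by compactness.

Suppose that $t_1<t_2$ in (c). With the plus sign, the ray would be on $\p\Omega$ and point inward at the time $t_2-t_1\in(0,\ell(y)]$, which is impossible. With the minus sign, the evenness of $h$ would give $p=-p$ at the time $(t_1+t_2)/2$. By strict convexity, the two velocities at a self-intersection are therefore not parallel. So the self-intersections are isolated, and there are finitely many.
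\end{proof}

\begin{lemma}\label{cover}
The set $D_a$ has full measure in $B_a$. If $U$ is dense in $D_a$, the points $x(y,t)$ with $y\in U$ and $0<t<\ell(y)$ are dense in $\Omega$.
\end{lemma}

\begin{proof}
The map $(y,t)\mapsto(x,p)$ is injective for $0<t<\ell(y)$. By \eqref{contact} it takes $(d\alpha)^2\wedge dt$ to the Liouville volume, which is finite over $\Omega$. Hence $\ell<\infty$ almost everywhere. The points of $\{h=1\}$ over $\p\Omega$ with tangential velocity form a three-dimensional manifold, and its flow-out has measure zero. This proves the first claim.

Given $x\in\Omega$, take a shortest path from $\p\Omega$ to $x$ in the Finsler metric dual to $h$. It is a ray with $\eta=0$ that stays in $\Omega$ after its start. So $x=x(y,t)$ with $y\in B_a$ and $t<\ell(y)$. This inequality persists for nearby $y$, and $U$ is dense in $B_a$.
\end{proof}

\subsection{Low frequency approximations}
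By \eqref{ks} we can fix $\theta\in(1/2,1)$ with
\begin{equation}\label{theta}
2\theta(k-2)>s+6 .
\end{equation}
The parameter $\lambda$ tends to infinity through the powers of two. We split $a=a_\lambda+r_\lambda$, with $a_\lambda$ smooth and
\begin{equation}\label{split}
\|r_\lambda\|_{C^j}=O(\lambda^{\theta(j-k)})\ \ (j\le k),\qquad
\|a_\lambda\|_{C^j}=O(\lambda^{\theta(j-k)})\ \ (j\ge k).
\end{equation}
For a general $C^k$ field this is achieved by a smooth Fourier cut-off at the frequency $\lambda^\theta$. For the random field we let $r_\lambda$ be the part of $a-a_0$ with frequencies $|n|>\lambda^\theta$. Then \eqref{split} holds almost surely, since $\sum|n|^k|\hat a(n)|<\infty$. Moreover, $r_\lambda$ and $a_\lambda$ are independent.

A family $f_\lambda$ of smooth functions is \emph{slow} if $\p^\beta f_\lambda=O(\lambda^{\theta|\beta|})$ for all $\beta$. It is \emph{tame} if it is bounded and its first derivatives are slow. Tameness is preserved by composition, by solving uniformly non-degenerate implicit equations, and by taking the flow of a vector field over a bounded time. This follows by induction on $|\beta|$, using Gr\"onwall's inequality for flows. Indeed, for tame $f$ and $g$, a chain rule term $f^{(m)}(g)\,\p^{\beta_1}g\cdots\p^{\beta_m}g$ with $\sum\beta_i=\beta$ is $O(\lambda^{\theta(|\beta|-1)})$.

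Objects that belong to $a_\lambda$ carry the subscript $\lambda$. We use local coordinates on $T^*\p\Omega$. A small neighborhood of $y_0\in D_a$ lies in $D_{a_\lambda}$ for large $\lambda$. There $x_\lambda,p_\lambda,\ell_\lambda,z_\lambda$ and $\zeta_\lambda$ are tame, and they converge in $C^2$ to the corresponding functions for $a$.

\subsection{Linearization}
Let $u_\lambda(y,t)$ be a unit eigenvector for the largest eigenvalue of $\Gamma_{a_\lambda(x_\lambda)}(p_\lambda)$. For a field $r$ we define
\[
I_\lambda r(y)=\int_0^{\ell_\lambda(y)}q_{r(x_\lambda)}(u_\lambda,p_\lambda)\,dt
=\int_0^{\ell_\lambda(y)}\langle m_\lambda(y,t),r(x_\lambda(y,t))\rangle\,dt .
\]
The weight $m_\lambda(y,t)\in E$ is tame. It is bounded away from zero, because $\langle m_\lambda,a_\lambda(x_\lambda)\rangle=1$. The next lemma is a paralinearization in the spirit of \cite{Bony}.

\begin{lemma}\label{linear}
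Suppose that $\Sigma_a=\Sigma_{\tilde a}$ near $y_0\in D_a\cap D_{\tilde a}$. Then there is a slow family $b_\lambda$ such that, uniformly near $y_0$,
\[
I_\lambda r_\lambda-\tilde I_\lambda\tilde r_\lambda=b_\lambda+O(\lambda^{-2\theta(k-2)}).
\]
\end{lemma}

\begin{proof}
Put $\epsilon=\lambda^{-\theta(k-2)}$, fix $y$, and consider the fields $a_\lambda+\tau r_\lambda$, $0\le\tau\le1$. They are bounded in $C^3$, and $\|r_\lambda\|_{C^2}=O(\epsilon)$. Differentiate the Hamilton equations, the initial condition and the equation for the return time with respect to $\tau$. This shows that the first derivatives of $(\ell,z,\zeta)$ are $O(\epsilon)$ and that the second derivatives are $O(\epsilon^2)$.

We have $\ell=\int p\cdot dx$, and the initial point is fixed. Integrating by parts and differentiating the identity $h=1$, we obtain
\[
\p_\tau\ell-\zeta\cdot\p_\tau z=\int_0^\ell(\p_\tau p\cdot\dot x-\dot p\cdot\p_\tau x)\,dt=-\int_0^\ell(\p_\tau h)(x,p)\,dt .
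\]
At $\tau=0$ the right-hand side is $-\frac12I_\lambda r_\lambda$, by the formula for the derivative of a simple eigenvalue. Let now $(\ell,z,\zeta)$ denote the common data of $a$ and $\tilde a$. Taylor's formula gives
\[
\ell-\ell_\lambda-\zeta_\lambda\cdot(z-z_\lambda)=-\tfrac12I_\lambda r_\lambda+O(\epsilon^2).
\]
The same formula holds for $\tilde a$. In it we may replace $\tilde\zeta_\lambda$ by $\zeta_\lambda$, since both $\tilde\zeta_\lambda-\zeta_\lambda$ and $z-\tilde z_\lambda$ are $O(\epsilon)$. Subtraction gives the claim with
$b_\lambda=2(\ell_\lambda-\tilde\ell_\lambda-\zeta_\lambda\cdot(z_\lambda-\tilde z_\lambda))$.
\end{proof}

\section{Pairing with oscillating test functions}\label{sec:pairing}

Fix $\chi\in C_0^\infty(-1,1)$ with $\chi\ge0$ and $\chi=1$ near zero. For a convergent sequence $\mu_\lambda\to\mu$ in $\R^4$ we set
\begin{equation}\label{test}
\psi_\lambda(y)=\chi(\lambda^\theta|y-y_0|)\,e^{i\lambda\mu_\lambda\cdot(y-y_0)} .
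\end{equation}

\subsection{Directions outside the cone}
The following lemma is a microlocal form of John's range condition for the X-ray transform \cite{John}.

\begin{lemma}\label{outside}
Let $a$ be any admissible $C^k$ field, $y_0\in D_a$ and $\mu\notin\mathcal C_a(y_0)$. Then $\int\psi_\lambda I_\lambda r_\lambda\,dy=O(\lambda^{-N})$ for all $N$.
\end{lemma}

\begin{proof}
Choose an open interval $J\supset[0,\ell(y_0)]$ so small that $\mu\notin L(y_0,t)$ for $t\in\bar J$. By transversality we may also assume that, for $y$ near $y_0$, $t\in J$ and large $\lambda$, we have $x_\lambda(y,t)\in\Omega$ exactly when $0<t<\ell_\lambda(y)$. The pairing is then a finite sum of integrals
\[
\iint f_\lambda(x_\lambda(y,t))\,g_\lambda(y,t)\,e^{i\lambda\mu_\lambda\cdot(y-y_0)}\,dy\,dt .
\]
Here $f_\lambda$ is a component of $1_\Omega r_\lambda$, and $g_\lambda$ is slow and compactly supported in $\{|y-y_0|<\lambda^{-\theta}\}\times J$.

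By the definition of $L$, the covector $(\mu,0)$ does not vanish on $\ker dx(y_0,t)$ for any $t\in\bar J$. Project $(\mu_\lambda,0)$ orthogonally on $\ker dx_\lambda$ and normalize. This gives a vector field $V$ with slow coefficients such that $Vx_\lambda=0$ and $V(\mu_\lambda\cdot y)=1$. In particular, $V(f_\lambda\circ x_\lambda)=0$ in the sense of distributions. An integration by parts therefore replaces $g_\lambda$ by $i\lambda^{-1}\operatorname{div}(g_\lambda V)$. After $N$ steps the integral is $O(\lambda^{-(1-\theta)N})$.
\end{proof}

\subsection{Pairings generated by the white noise}
Let $a$ be the field \eqref{random}. We cover $T^*\p\Omega$ by finitely many charts. Fix a point $y_0$ in one of them, a time $t_0>0$ and a vector $\mu^0\in\R^4$. Let $\mu_\lambda$ and $\mu$ be the orthogonal projections of $\mu^0$ on $L_\lambda(y_0,t_0)$ and $L(y_0,t_0)$, whenever these planes are defined.

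\begin{lemma}\label{inside}
The following holds almost surely. Suppose that $a$ is admissible, $y_0\in D_a$, $t_0<\ell(y_0)$ and $\mu\ne0$, and that $x(y_0,t_0)$ is not a self-intersection point of the ray. Then for all large $\lambda$
\[
\Big|\int\psi_\lambda I_\lambda r_\lambda\,dy\Big|\ge\lambda^{-s-6}.
\]
\end{lemma}

\begin{proof}
Define $T_\lambda(r)=\int\psi_\lambda I_\lambda r\,dy$ if $a_\lambda$ is admissible, the ball $|y-y_0|\le\lambda^{-\theta}$ lies in the chart and in $D_{a_\lambda}$, and $t_0<\ell_\lambda(y_0)$. Otherwise put $T_\lambda=0$. The functional $T_\lambda$ depends only on $a_\lambda$. Conditionally on $a_\lambda$, the variable $T_\lambda(r_\lambda)$ is therefore a centered complex-valued Gaussian. Let $v_\lambda^2$ be its conditional variance. Its real or its imaginary part has variance at least $v_\lambda^2/2$, whence
\[
\mathbb P\big(|T_\lambda(r_\lambda)|<v_\lambda/\lambda\big)\le2/\lambda .
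\]
By the Borel--Cantelli lemma, almost surely $|T_\lambda(r_\lambda)|\ge v_\lambda/\lambda$ for all large $\lambda$. Since $5\theta<5$, it remains to prove that
\begin{equation}\label{variance}
v_\lambda\ge c\,\lambda^{-s-5\theta}
\end{equation}
for large $\lambda$, for each realization that satisfies \eqref{split} and the hypotheses. The constant $c>0$ may depend on the realization.

Let $\Pi_\lambda$ be the projection on the frequencies $|n|>\lambda^\theta$. Writing $v_\lambda^2$ in the Fourier basis and using the Cauchy--Schwarz inequality, we get for every smooth complex field $w$
\begin{equation}\label{CS}
|T_\lambda(\Pi_\lambda w)|\le\delta^{-1}v_\lambda\|w\|_{H^s}.
\end{equation}
Put $x_*=x_\lambda(y_0,t_0)$ and define $\xi$ by $\xi\cdot dx_\lambda(y_0,t_0)=(\mu_\lambda,0)$. Then $\xi$ has a nonzero limit. We take
\[
w(x)=m_\lambda(y_0,t_0)\,\chi(\lambda^\theta|x-x_*|)\,e^{-i\lambda\xi\cdot(x-x_*)} .
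\]
Its Fourier coefficients are $O(\lambda^{-3\theta}(1+\lambda^{-\theta}|n+\lambda\xi|)^{-N})$ for all $N$. Thus $\|w\|_{H^s}=O(\lambda^s)$, and $w-\Pi_\lambda w=O(\lambda^{-N})$ uniformly for all $N$.

The ray from $y_0$ passes only once through $x(y_0,t_0)$, and it does so with nonzero velocity. Hence the integrand of $T_\lambda(w)$ is supported where $|y-y_0|+|t-t_0|=O(\lambda^{-\theta})$. By the choice of $\xi$, its phase there is
\[
\lambda\mu_\lambda\cdot(y-y_0)-\lambda\xi\cdot(x_\lambda(y,t)-x_*)=O(\lambda^{1-2\theta})=o(1).
\]
Its amplitude is non-negative, and it is bounded below by a positive constant on a five-dimensional ball of radius $c\lambda^{-\theta}$. So $\operatorname{Re}T_\lambda(w)\ge c\lambda^{-5\theta}$, and \eqref{CS} gives \eqref{variance}.
\end{proof}

\begin{theorem}\label{cones}
Almost surely the following holds for all $\tilde a$ and $U$ as in Theorem \ref{main}. For every $y\in U$ and $t\in[0,\ell(y)]$ there is $\sigma\in[0,\ell(y)]$ such that $\Lambda(y,t)=\tilde\Lambda(y,\sigma)$.
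\end{theorem}

\begin{proof}
Almost surely Lemma \ref{inside} holds simultaneously for all rational triples $(y_0,t_0,\mu^0)$. This event does not involve $\tilde a$ or $U$. Take such a triple, with $y_0\in U$, that satisfies the hypotheses of the lemma, and suppose that $\mu\notin\mathcal C_{\tilde a}(y_0)$. We pair the identity of Lemma \ref{linear} with $\psi_\lambda$. The contribution of $\tilde I_\lambda\tilde r_\lambda$ is $O(\lambda^{-N})$ by Lemma \ref{outside}. So is that of $b_\lambda$, by integration by parts, since $b_\lambda$ is slow and $\mu\ne0$. Hence $\lambda^{-s-6}=O(\lambda^{-2\theta(k-2)})$, which contradicts \eqref{theta}.

Thus $\mu\in\mathcal C_{\tilde a}(y_0)$. By Lemma \ref{rays}(c), only finitely many $t_0$ were excluded for each $y_0$. The set $\{(y,\mu);\ \mu\in\mathcal C_{\tilde a}(y)\}$ is closed in $T^*U$. So $\mathcal C_a(y)\subset\mathcal C_{\tilde a}(y)$ for all $y\in U$, by density.

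By Lemma \ref{rays}(a), the plane $\Lambda(y,t)$ is the union of its intersections with the planes $\tilde\Lambda(y,\sigma)$. By Lemma \ref{rays}(b), only finitely many of these intersections are nonzero. One of them must be the whole plane.
\end{proof}

\section{Slowness surfaces}\label{sec:algebra}

\subsection{Regular tensors}
Let $\SS$ be the six-dimensional space of real symmetric $3\times3$ matrices. Since $q_a(u,p)=q_a(p,u)$, there is a unique symmetric bilinear form $Q_a$ on $\SS$ with
\[
Q_a(uu^T,pp^T)=q_a(u,p).
\]
If $Q_a=0$, then $a_{ijlm}$ is symmetric in $(i,j)$ and antisymmetric in $(j,m)$, so it vanishes. By dimension, $a\mapsto Q_a$ identifies $E$ with the space of all symmetric bilinear forms on $\SS$.

We call $a\in E$ \emph{regular} if
\begin{itemize}
\item[(R1)] the map $M(p,\tau)=\tau^2I-\Gamma_a(p)$ from $\C^4\setminus0$ to $\SS\otimes\C$ is transversal to the manifolds of matrices of rank $2$, $1$ and $0$,
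\item[(R2)] the matrices $\Gamma_a(p)$, $p\in\R^3$, span $\SS$, and
\item[(R3)] if $B\in GL(3,\R)$ and $q_a(Bu,p)=q_a(u,Bp)$ for all $u,p$, then $B$ is scalar.
\end{itemize}

\begin{lemma}\label{regular}
Almost every $a\in E$ is regular.
\end{lemma}

\begin{proof}
For complex $p\ne0$ the map $a\mapsto\Gamma_a(p)=Q_a(\cdot,pp^T)$ is onto, and $M(0,\tau)$ is invertible for $\tau\ne0$. By the algebraic version of Sard's theorem, (R1) holds outside a proper algebraic subset of $E\otimes\C$. Such a set meets $E$ in a null set. Condition (R2) says that $Q_a$ is non-degenerate.

Write $\beta X=BXB^T$. The identity in (R3) reads $Q_a(\beta X,Y)=Q_a(X,\beta Y)$ for $X,Y\in\SS$. For fixed $B$, the number of independent linear conditions on $Q_a$ is the rank of the map
\[
X\wedge Y\mapsto\beta X\odot Y-X\odot\beta Y,
\]
where $\odot$ is the product in the symmetric algebra of $\SS$.

If $B$ is not scalar, choose $X=uu^T$ with $Bu$ not parallel to $u$. By unique factorization, $\beta X\odot Y=X\odot\beta Y$ forces $Y\in\R X$. So the map is injective on $X\wedge\SS$, and its rank is at least $5$.

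If $B^2$ is not scalar, choose $u$ with $B^2u$ not parallel to $u$. Then no two of $u,Bu,B^2u$ are parallel, so $X,\beta X,\beta^2X$ are linearly independent. Suppose that $X\wedge Y+\beta X\wedge Y'$ is in the kernel. Modulo $X$ and $\beta X$ we get $\beta^2X\odot Y'=0$, that is, $Y'\in\operatorname{span}(X,\beta X)$. The element then lies in $X\wedge\SS$ and hence vanishes. So the rank is at least $\dim(X\wedge\SS+\beta X\wedge\SS)=9$.

Up to a scalar factor, $B$ depends on $8$ parameters. A non-scalar $B$ with scalar square is a multiple of an involution, and the involutions depend on $4$ parameters. So (R3) fails on a semialgebraic set of dimension at most $\max(8+12,\,4+16)=20$.
\end{proof}

\subsection{Affine equivalence}
A matrix $A$ is \emph{conformal} if $A=\kappa C$ with $\kappa>0$ and $C\in O(3)$. The conformal matrices act on $E$ by
\[
\Gamma_{A_*a}(Ap)=C\,\Gamma_a(p)\,C^T .
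\]

The proof of the next theorem uses the classical relation between a symmetric determinantal surface and its nodes, see \cite{Catanese}. We need the following result from \cite{Jozefiak}. Let the ideal generated by the $2\times2$ minors of a symmetric $3\times3$ matrix over a polynomial ring over $\C$ be proper. Then its height is at most $3$. If the height is $3$, the ideal is perfect, so that all its associated primes have height $3$.

\begin{theorem}\label{algebra}
Let $a,\tilde a\in E$ satisfy (A1) and (A2), and let $a$ be regular. Suppose that $p\mapsto Ap+b$, with $A\in GL(3,\R)$, maps a nonempty open piece of the slowness surface of $a$ into that of $\tilde a$. Then $b=0$, $A$ is conformal, and $\tilde a=A_*a$.
\end{theorem}

\begin{proof}
Let $P=\det M$. The matrices of rank $1$ and $0$ have codimensions $3$ and $6$. So by (R1), $M\neq0$ on $\C^4\setminus0$, the set where $M$ has rank at most one is a cone $Z$ consisting of at most finitely many lines, and $dP\ne0$ at the other zeros of $P$. Two non-constant factors of $P$ would have a common zero set of dimension at least two, on which $dP=0$. Hence $P$ is irreducible.

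The sextic $\det(\tau^2I-\Gamma_{\tilde a}(Ap+\tau b))$ vanishes on a piece of $\{P=0\}\cap\R^4$ of real dimension three. This piece is Zariski dense in $\{P=0\}$, so the sextic is a constant multiple of $P$. In particular, it is even in $\tau$. The term linear in $\tau$ gives $b\cdot\nabla\det\Gamma_{\tilde a}\equiv0$. Euler's identity yields $\det\Gamma_{\tilde a}(b)=0$, and $b=0$ by (A1). Comparing the coefficients of $\tau^6$, we get
\[
\det\tilde M=P,\qquad\text{where }\tilde M=\tau^2I-\Gamma_{\tilde a}(Ap).
\]

Let $\mathcal I$ and $\tilde{\mathcal I}$ be the ideals of $\C[p,\tau]$ generated by the entries of $\adj M$ and $\adj\tilde M$. We claim that $\mathcal I\subset\tilde{\mathcal I}$. The ideal $\tilde{\mathcal I}$ contains $P$ and its first derivatives, so its zero set lies in $Z$. Thus it has height $3$, and the maximal ideal of the origin is not associated to it. It is therefore enough to prove the inclusion in the local ring of each point of $Z\setminus0$. There $M$ is congruent to the direct sum of a unit and a block $\left(\begin{smallmatrix}f_1&f_2\\f_2&f_3\end{smallmatrix}\right)$ that vanishes at the point. The differentials $df_1,df_2,df_3$ are independent by (R1). Locally $\mathcal I=(f_1,f_2,f_3)$, and $P$ is a unit times $f_1f_3-f_2^2$. So $P$ and its first derivatives generate $\mathcal I$ locally, which proves the claim.

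Both ideals are generated by quartic forms. Hence $\adj M=T(\adj\tilde M)$ for a constant linear map $T$ of $\SS\otimes\C$. We have
\[
\adj(\tau^2I-\Gamma)=\tau^4I+\tau^2(\Gamma-(\tr\Gamma)I)+\adj\Gamma,
\]
and the two traces agree since $\det\tilde M=\det M$. It follows that $TI=I$ and $T\,\Gamma_{\tilde a}(Ap)=\Gamma_a(p)$. By (R2), $T$ is invertible and real.

Let $u\in\C^3\setminus0$. The condition $\Gamma_a(p)u\in\C u$ consists of two homogeneous quadratic equations, so it has a solution $p\ne0$. Then $M(p,\tau)u=0$ for some $\tau$. Suppose that $u$ avoids the finitely many planes that occur as kernels of $M$ on $Z\setminus0$. Then $M(p,\tau)$ has rank two, and $\adj M(p,\tau)$ is a nonzero multiple of $uu^T$. As $\tilde M(p,\tau)$ is singular, $T^{-1}(uu^T)$ has rank one. By continuity this holds for all $u\ne0$.

So $T^{-1}$ induces an automorphism of the Veronese surface $\{[uu^T]\}\cong\C P^2$. The automorphisms of $\C P^2$ are linear, whence $T^{-1}X=CXC^T$ for some $C\in GL(3,\C)$. Since $T$ is real, $\bar C=\pm C$. Since $CC^T=I$, the matrix $C$ is real and orthogonal. We have shown that
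\[
q_{\tilde a}(Cu,Ap)=q_a(u,p).
\]
Put $B=C^{-1}A$. Then $q_a(Bu,p)=q_{\tilde a}(Au,Ap)$ is symmetric in $u$ and $p$. So $q_a(Bu,p)=q_a(u,Bp)$, and $B=\kappa I$ by (R3). Changing the sign of $C$ if necessary, we have $\kappa>0$.
\end{proof}

\subsection{Values of the random field}
Property (G2) below is an analogue of the absence of local isometries for generic metrics \cite{Sunada}.

\begin{lemma}\label{values}
The field \eqref{random} almost surely satisfies:
\begin{itemize}
\item[(G1)] $a(x)$ is regular for a dense set of $x\in\Omega$, and
\item[(G2)] if $x,x'\in\bar\Omega$, $A$ is conformal and $a(x')=A_*a(x)$, then $x'=x$ and $A=\pm I$.
\end{itemize}
\end{lemma}

\begin{proof}
Each $a(x)$ has a density in $E$, so Lemma \ref{regular} gives (G1) at the rational points.

To prove (G2), consider first the pairs with $x_i\ne x_i'$ for a fixed $i$. We condition on all Fourier coefficients of $a$ except those of $1$ and $\sin x_i$. These two have a joint density in $E^2=\R^{42}$. As $\sin x_i\ne\sin x_i'$, they are $C^1$ functions of $x,x',a(x)$ and $a(x')$. So the values for which (G2) fails at such a pair lie in a $C^1$ image of the set of all $(x,x',A,a(x))$. This set has dimension $3+3+4+21<42$, and the image is null.

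For $x'=x$, let $N\subset E$ be the set of tensors fixed by some conformal $A\ne\pm I$. We have $|A_*e|=\kappa^{-2}|e|$, and $-I$ acts trivially. So every $e\in N$ is fixed by a rotation $C\ne I$. The matrices in $\SS$ that commute with $C$ form a subspace of dimension $2$ or $4$. The form $Q_e$, viewed as a symmetric operator, preserves this subspace, and this imposes $8$ conditions. Hence $\dim N\le3+13=16$. Condition on the non-constant part $a'$ of $a$. Then $a$ takes a value in $N$ only if its constant part lies in $N-a'(\bar\Omega)$. This is a null set, since $16+3<21$.
\end{proof}

\section{Recovery of the stiffness tensor}\label{sec:recovery}

We fix an admissible realization $a$ for which the conclusions of Theorem \ref{cones} and Lemma \ref{values} hold. Let $\tilde a$ and $U$ be as in Theorem \ref{main}, and write
\[
G=\{(y,t);\ y\in U,\ 0<t<\ell(y)\}.
\]

\begin{lemma}\label{local}
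Let $\sigma$ be a $C^{k-2}$ function on an open subset of $G$, with $0\le\sigma\le\ell$ and $\Lambda(y,t)=\tilde\Lambda(y,\sigma(y,t))$. Then $\sigma-t$ is locally constant. Moreover, there is locally a $C^{k-2}$ map $\varphi$ such that $A=(d\varphi^T)^{-1}$ is conformal and
\[
\tilde x(y,\sigma)=\varphi(x(y,t)),\qquad\tilde p(y,\sigma)=Ap(y,t),\qquad\tilde a\circ\varphi=A_*a .
\]
\end{lemma}

\begin{proof}
Put $f=\sigma-t$, and evaluate all functions with a tilde at $(y,\sigma(y,t))$. Let $F$ be a fibre of $(y,t)\mapsto x$. It is a surface, and its tangent vectors are $(Y,-\alpha(Y))$ with $Y\in\Lambda(y,t)$. Such a $Y$ also lies in $\tilde\Lambda(y,\sigma)$, so $\tilde x_Y(\sigma)=0$. Therefore
\[
d\tilde x=\dot{\tilde x}\,df\quad\text{on }F .
\]
Suppose that $df\ne0$ at a point of $F$. Near that point, $\tilde x=g(f)$ on $F$ for some curve $g$, and $\dot{\tilde x}=g'(f)$. So $\tilde x$ and $\dot{\tilde x}$ are constant on the level curves of $f$ in $F$. By strict convexity, so is $\tilde p$. But $y$ has nonzero derivative along these curves, and $(y,\sigma)\mapsto(\tilde x,\tilde p)$ is an immersion. This is a contradiction.

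Hence $f$ and $\tilde x$ are locally constant on the fibres. So locally $f=f_0(x)$ and $\tilde x=\varphi(x)$. By \eqref{contact} for the two fields, $\tilde p\cdot d\tilde x=p\cdot dx+df$, that is,
\[
d\varphi(x)^T\,\tilde p=p+\nabla f_0(x).
\]
For fixed $x$, the vector $p$ runs through an open piece of the slowness surface of $a(x)$. This piece lies in no plane, so $d\varphi(x)$ is invertible. If $a(x)$ is regular, Theorem \ref{algebra} shows that $\nabla f_0(x)=0$, that $A$ is conformal, and that $\tilde a(\varphi(x))=A_*a(x)$. By (G1) and continuity this holds for all $x$.
\end{proof}

A priori the shift $\sigma-t$ could differ from one part of a ray to another. The travel times exclude this.

\begin{lemma}\label{noshift}
We have $\Lambda(y,t)=\tilde\Lambda(y,t)$ for all $(y,t)\in G$.
\end{lemma}

\begin{proof}
Consider the set of triples $(y,t,\sigma)$ with $(y,t)\in G$, $0\le\sigma\le\ell(y)$ and $\Lambda(y,t)=\tilde\Lambda(y,\sigma)$. By Lemma \ref{rays}(b) and the implicit function theorem, it is a countable union of compact sets, each contained in the graph of a $C^{k-2}$ function $\sigma(y,t)$. Their projections cover $G$ by Theorem \ref{cones}. By Baire's theorem, the interiors of the projections have dense union in $G$. Lemma \ref{local} applies on each of these interiors.

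Thus, for a dense set of $(y,t)\in G$, there are $\sigma\in[0,\ell(y)]$ and a conformal $A$ such that
\begin{gather}
\Lambda(y,t)=\tilde\Lambda(y,\sigma),\qquad\p_t\Lambda(y,t)=\p_\sigma\tilde\Lambda(y,\sigma),\label{rel1}\\
\tilde p(y,\sigma)=Ap(y,t),\qquad\tilde a(\tilde x(y,\sigma))=A_*a(x(y,t)).\label{rel2}
\end{gather}
The factor $\kappa=|\tilde p|/|p|$ is bounded above and below. By compactness, such $\sigma$ and $A$ exist for all $y\in U$ and $t\in[0,\ell(y)]$.

Fix $y$ and write $\ell=\ell(y)$. Let $R\subset[0,\ell]^2$ be the compact set of pairs $(t,\sigma)$ that satisfy \eqref{rel1} and, for some conformal $A$, \eqref{rel2}. Suppose that $(t_1,\sigma),(t_2,\sigma)\in R$. Then \eqref{rel2} and (G2) give $x(y,t_1)=x(y,t_2)$ and $p(y,t_1)=\pm p(y,t_2)$. So $t_1=t_2$ by Lemma \ref{rays}(c). Hence $R$ is the graph $t=\tau(\sigma)$ of a continuous function on a compact set $K\subset[0,\ell]$, and $\tau(K)=[0,\ell]$.

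Compose $\tilde\Lambda(y,\cdot)$ with a local left inverse of the immersion $\Lambda(y,\cdot)$. By \eqref{rel1}, this exhibits $\tau$ locally as the restriction of a $C^1$ function whose derivative equals $1$ on $K$. Therefore the Lebesgue measures satisfy $\ell=|\tau(K)|\le|K|$. As $K$ is closed, $K=[0,\ell]$. Then $\tau'=1$ on $[0,\ell]$, and $\tau$ is the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For the first claim we may assume that $U$, and hence $G$, is connected. By Lemma \ref{noshift}, we can apply Lemma \ref{local} with $\sigma=t$ near every point of $G$. By Liouville's theorem, each of the conformal maps $\varphi$ is the restriction of a similarity, or of an inversion followed by a similarity. Two such maps that agree on an open set are equal. So a single $\varphi$ satisfies $\tilde x=\varphi\circ x$ on $G$.

Letting $t\to0$, we see that $\varphi$ fixes an open piece of $\p\Omega$ pointwise. There $d\varphi$ is conformal, is the identity on the tangent plane, and maps the inward vector $\dot x$ to the inward vector $\dot{\tilde x}$. So $d\varphi=I$ on this piece. The differential of an inversion is not constant on any surface. Hence $\varphi$ is a similarity, and then it is the identity. Lemma \ref{local} now gives $\tilde a=a$ along the rays from $U$. The second claim follows from Lemma \ref{cover}.
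\end{proof}

\begin{proof}[Proof of Corollary \ref{baire}]
Let $U$ run through a countable base of relatively compact open subsets of $T^*\p\Omega$. Let $\mathcal O_U$ be the set of admissible pairs $(a,\tilde a)\in C^{k-1}\times C^{k-1}$ such that $\bar U\subset D_a\cap D_{\tilde a}$ and $a\ne\tilde a$ somewhere on the $a$-rays from $U$. It is open, so it is an increasing union of closed sets $\mathcal O_{U,j}$. Let $K_j$ be the closure in $C^{k-1}$ of the ball of radius $j$ in $C^k$. It is compact. Let $F_{U,j}$ be the set of $a\in C^k$ for which some $\tilde a\in K_j$ satisfies $(a,\tilde a)\in\mathcal O_{U,j}$ and $\Sigma_a=\Sigma_{\tilde a}$ on $U$.

The data depend continuously on the pair in $\mathcal O_U$, so $F_{U,j}$ is closed. Every admissible field without the property in Theorem \ref{main} lies in some $F_{U,j}$. Suppose that $F_{U,j}$ has an interior point $a_0$, which we may take to be smooth. Choose $s$ with $k+3<s<2k-12$. For small $\delta$ the field \eqref{random} lies in $F_{U,j}$ with positive probability. This contradicts Theorem \ref{main} with $k-1$ in place of $k$.
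\end{proof}

\appendix
\section{Gaussian beams for the elastic system}

We prove Corollary \ref{waves} using the standard Gaussian beam construction, see \cite{Ralston}. We include the computation because the coefficients have finite smoothness.

Let $\nabla^s$ be the symmetric gradient. If $\mathbf u$ solves \eqref{elastic}, then $\mathbf U=(\rho^{1/2}\p_t\mathbf u,\,c^{1/2}\nabla^s\mathbf u)$ solves a symmetric hyperbolic system
\[
\p_t\mathbf U+iH(x,D)\mathbf U+H'(x)\mathbf U=0,\qquad
H(x,p)=-\begin{pmatrix}0&N^T\\N&0\end{pmatrix}.
\]
Here $D=-i\nabla$, $H'\in C^{k-1}$ and $Nu=\frac12a^{1/2}(up^T+pu^T)$. Since $N^TN=\Gamma_a(p)$, the number $h$ is a simple eigenvalue of $H$. Along a ray $(x(t),p(t))$, $t_0\le t\le t_1$, we have $h=1$, with the unit eigenvector $e=(u,-Nu)/\sqrt2$, where $u$ is the unit polarization.

We substitute
\[
\lambda^{3/4}e^{i\lambda p(t)\cdot(x-x(t))}\sum_{j=0}^2\lambda^{-j/2}V_j(t,w),\qquad w=\lambda^{1/2}(x-x(t)),
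\]
with $V_j$ of Schwartz class in $w$. Let $H_j$ and $h_j$ be the Taylor terms of degree $j$ of $H$ and $h$ at $(x(t),p(t))$, evaluated at $(w,D_w)$. By the Hamilton equations, the system acts on the sum as
\[
i\lambda(H_0-1)+i\lambda^{1/2}(H_1-h_1)+\big(\p_t+iH_2+H'(x(t))\big)+O(\lambda^{-1/2}).
\]
Take $V_0=v(t,w)e$. Since $e^T(H_1-h_1)e=0$, the terms of order $\lambda^{1/2}$ cancel if $V_1=-R(H_1-h_1)V_0$. Here $R$ is the inverse of $H_0-1$ on $e^\perp$, and $Re=0$. The terms of order one can be cancelled by $V_2$ if their component along $e$ vanishes. By the second order perturbation formula for a simple eigenvalue, $e^TH_2e-e^TH_1RH_1e$ is the Weyl quantization $h_2^{\rm W}$ plus a function of $t$. So this condition reads
\[
\p_tv+ih_2^{\rm W}v+\gamma(t)v=0
\]
for a scalar $\gamma$. As $h_2$ is a real quadratic form, the solution with $v(t_0,w)=e^{-|w|^2}$ is a nonzero Gaussian for all $t$.

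Let $\phi$ be the function $\lambda^{3/4}e^{i\lambda p(t_0)\cdot(x-x(t_0))}e^{-|w|^2}$, cut off near $x(t_0)$. We prescribe at the time $t_0$
\[
\p_t\mathbf u=(2\rho(x(t_0)))^{-1/2}\phi\,u(t_0),\qquad\mathbf u=i\lambda^{-1}\p_t\mathbf u .
\]
Then $\mathbf U(t_0)=\phi e+O(\lambda^{-1/2})$ in $L^2$. By the energy estimate, $\mathbf U(t_1)$ is within $O(\lambda^{-1/2})$ of a Gaussian packet of fixed nonzero norm centered at $(x(t_1),p(t_1))$.

\begin{proof}[Proof of Corollary \ref{waves}]
The fields $a=c/\rho$ and $\tilde a=\tilde c/\tilde\rho$ agree on $\p\Omega$, so $B_a=B_{\tilde a}$. By Lemma \ref{cover}, $U=D_a\cap D_{\tilde a}$ is dense in $D_a$. It is enough to show that $\Sigma_a(y)=\Sigma_{\tilde a}(y)$ for $y\in U$. This claim is symmetric in the two media, so we may assume that $\ell(y)\le\tilde\ell(y)$.

Follow both rays from $t_0=-\epsilon$ to $t_1=\ell(y)+\epsilon$, with $\epsilon>0$ small. They stay near $\bar\Omega$, where (A2) holds. They start outside $\bar\Omega$ from the same point of the phase space, and $x(t_1)\notin\bar\Omega$. The initial data above are thus the same for the two media, so $\mathbf U(t_1)=\tilde{\mathbf U}(t_1)$ near $x(t_1)$. Hence the inner product of $\mathbf U(t_1)$ and $\tilde{\mathbf U}(t_1)$ has a nonzero limit as $\lambda\to\infty$. Packets with different centers are asymptotically orthogonal, so the two rays coincide at $t_1$. As the media agree outside $\Omega$, the rays also coincide at the time $\ell(y)$. Therefore $\tilde\ell(y)=\ell(y)$ and $\Sigma_{\tilde a}(y)=\Sigma_a(y)$.
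\end{proof}

\end{document}
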